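\documentclass{article}
\usepackage[left=1.3in,right=1in,top=1in,bottom=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[subsection]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem*{mainteo}{Theorem}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\Qu}{\mathbb H}
\newcommand{\Hy}{\mathbf H}
\newcommand{\Hil}{\mathcal H}
\newcommand{\n}{\mathfrak n}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}

\title{Bi-Lipschitz equivalence of the infinite-dimensional\\ real, complex and quaternionic hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The three separable infinite-dimensional hyperbolic spaces are shown to be bi-Lipschitz homeomorphic. Hence the quasi-isometric rigidity theorems of Mostow, Pansu and Tukia fail in infinite dimension, and the infinite-dimensional Heisenberg groups are quasisymmetrically equivalent to Hilbert space.
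\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

In Section 6 of \cite{Gromov}, Gromov proposed to study the infinite-dimensional analogues of the symmetric spaces of non-compact type. In rank one these are the hyperbolic spaces $\Hy^\infty_\R$, $\Hy^\infty_\C$ and $\Hy^\infty_\Qu$ over the reals, the complex numbers and the quaternions. Much is now known about their isometries and about group actions on them, see \cite{BIM,DSU,Duchesne,DS,Monod}. This paper concerns their quasi-isometries.

In finite dimension three classical theorems govern the subject. By Mostow \cite{Mostow}, quasi-isometric rank one symmetric spaces are homothetic. By Pansu \cite{Pansu}, every quasi-isometry of $\Hy^n_\Qu$, with $n\geq2$, is at bounded distance from an isometry. By Tukia \cite{Tukia}, every cobounded uniform quasi-action on $\Hy^n_\R$, with $n\geq3$, is quasi-conjugate to an isometric action. The proofs rest on quasiconformal analysis on the boundary, and the difficulty of carrying that theory to Hilbert space is pointed out in the introduction of \cite{DSU}. To my knowledge it has remained open whether any of the three theorems persists in infinite dimension. The following result (Theorem \ref{main}) settles the quasi-isometric classification.

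\begin{mainteo}
The separable infinite-dimensional hyperbolic spaces $\Hy^\infty_\R$, $\Hy^\infty_\C$ and $\Hy^\infty_\Qu$ are bi-Lipschitz homeomorphic to each other.
\end{mainteo}

It follows that the theorems of Pansu and Tukia fail too (Corollaries \ref{pansu} and \ref{tukia}). It also follows that the infinite-dimensional Heisenberg groups, with their Kor\'anyi metrics, are quasisymmetrically homeomorphic to Hilbert space (Corollary \ref{heis}).

The closest earlier results are embedding theorems. The space $\Hy^\infty_\R$ is totally geodesic in the other two. In the opposite direction, a snowflake of the infinite-dimensional Heisenberg group admits a bi-Lipschitz embedding in Hilbert space, by means of the metric of negative type of Lee \& Naor \cite{LN}; see Gr\"utzner \cite{Gru}. These embeddings are far from surjective, and surjectivity is the main difficulty here. A related flexibility phenomenon, not used below, is the recent bi-Lipschitz equivalence between the Hilbert ball and its sphere \cite{Hamad}.

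The proof reduces the linear dilatation of a diffeomorphism, that is, the ratio between the largest and the smallest stretch of its derivative, by a small perturbation. Iwaniec \cite{Iwaniec} discovered that a limited reduction is possible in $\R^n$ for $n\geq3$. In infinite dimension the dilatation can be brought below a universal constant. To do so, one multiplies the source and the target by the Hilbert sphere, which changes neither of them. One then wrinkles the source over one hemisphere and the target over the other, in the manner of Nash \cite{Nash}. The first wrinkle lowers the largest stretch and the second raises the smallest one, so the ratio improves at every point.

There are three sections. The first sets up a class of uniformly smooth maps and constructs bounded immersions of the Heisenberg groups from kernels of positive type. The second shows that these groups absorb the Hilbert sphere at any slowly varying scale. It relies on the parallel transport map of Terng \& Thorbergsson \cite{TT} and on uniform versions of classical devices of Klee \cite{Klee}, Mazur \cite{Mazur} and Kuiper \cite{Kuiper}. The third contains the reduction of the dilatation, the proof of the theorem and its consequences.

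\section{Preliminaries}

Throughout, $\F$ is $\R$, $\C$ or $\Qu$. The letter $\Hil$ denotes a separable infinite-dimensional real Hilbert space, $S$ its unit sphere and $e\in S$ a base point. Any two such spaces are identified when convenient. The letter $C$ denotes absolute constants, which may change from line to line.

\subsection{Hyperbolic spaces and Heisenberg groups}

For an $\F$-Hilbert space $L$, let $\Hy_\F(L)$ be the open unit ball of $L$ with the metric given by
\[\cosh d(x,y)=\frac{|1-\langle x,y\rangle|}{\sqrt{(1-|x|^2)(1-|y|^2)}}.\]
It is denoted $\Hy^\infty_\F$ when $L$ is separable and infinite-dimensional.

Let $V$ be a separable infinite-dimensional $\F$-Hilbert space and let $\omega(v,w)=\mathrm{Im}\langle v,w\rangle$. The \textit{Heisenberg group} is $N=V\times\mathrm{Im}\,\F$ with the product
\[(v,z)(v',z')=(v+v',\,z+z'+\omega(v,v')).\]
The same set, seen as a real Hilbert space, is denoted $\n$. Put $\alpha=dz-\omega(v,dv)$. Unless otherwise stated, $N$ carries the complete left-invariant \textit{Riemannian} metric $g=|dv|^2+|\alpha|^2$, with distance $d$. The maps $\delta_a(v,z)=(av,a^2z)$, for $a>0$, are automorphisms. If $\F=\R$, then $N$ is a Hilbert space.

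The semidirect product of $N$ with the group of the $\delta_a$ acts simply transitively on $\Hy^\infty_\F$ by isometries. This gives the horospherical coordinates $\Hy^\infty_\F=N\times(0,\infty)$. Consider the two metrics
\[g_\F=\frac{da^2+|dv|^2}{a^2}+\frac{|\alpha|^2}{a^4},\qquad g_0=\frac{da^2+|dv|^2+|\alpha|^2}{a^2}.\]
The first is invariant under the transitive action, so it is bi-Lipschitz equivalent to the hyperbolic metric. Denote $M=N\times(0,1]$. The next lemma uses ultrapowers and a separable reduction, as is customary in the nonlinear theory of Banach spaces (see \cite{HM}).

\begin{lem}\label{blowup}
If there is a bi-Lipschitz homeomorphism $(M,g_\F)\to(M,g_0)$ preserving $N\times\{1\}$, then $\Hy^\infty_\F$ and $\Hy^\infty_\R$ are bi-Lipschitz homeomorphic.
\end{lem}

\begin{proof}
For both metrics the distance from $(x,a)$ to $N\times\{1\}$ is $-\log a$. Choose base points for which this distance tends to infinity. The same then holds for their images. After left translations, which preserve $g_0$, the images are $(0,a_n)$ with $a_n\to0$. On the $g_0$-ball of radius $R$ about $(0,a_n)$ one has $|v|\leq R\exp(R)a_n$. So on these balls $g_0$ is asymptotic to the real hyperbolic metric $(da^2+|dv|^2+|dz|^2)/a^2$.

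By the formula for $\cosh d$, the pointed ultrapower of $\Hy_\F(L)$ is the hyperbolic space of the ultrapower of $L$. Taking pointed ultralimits thus gives a bi-Lipschitz bijection $G:\Hy_\F(L)\to\Hy_\R(L')$, for some infinite-dimensional Hilbert spaces $L$ and $L'$. Choose inductively increasing sequences of separable infinite-dimensional closed subspaces $L_j\subset L$ and $L_j'\subset L'$ with
\[G(\Hy_\F(L_j))\subset\Hy_\R(L'_j)\subset G(\Hy_\F(L_{j+1})).\]
Then $G$ maps $\Hy_\F(\overline{\bigcup L_j})$ onto $\Hy_\R(\overline{\bigcup L'_j})$.
\end{proof}

\subsection{Regular maps}

The main construction loses one derivative at each step and will be repeated infinitely often. For this reason it is carried out in a Gevrey class.

A \textit{scale} is a bounded smooth function $s:N\to(0,\infty)$, and $N_s$ denotes $N$ with the metric $g/s^2$. A \textit{model space} is a finite product of Hilbert spaces, copies of $S$ and spaces $N_s$. Model spaces are complete and contractible. Every point $x$ has a \textit{centred chart}, given on the three kinds of factors by
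\[\xi\mapsto x+\xi,\qquad x^\perp\ni\xi\mapsto\frac{x+\xi}{|x+\xi|},\qquad\n\ni\xi\mapsto x\cdot(s(x)\xi).\]
These charts identify each tangent space of $N_s$ isometrically with $\n$. Banach spaces, with their affine charts, are also allowed for operator-valued maps.

For a smooth map $f$, let $f_x$ be its expression in the charts centred at $x$ and $f(x)$, and put
\[\widehat f_x(z)=\sum_{k\geq1}\frac{\|D^kf_x(0)\|}{(k!)^2}\,z^k.\]
Observe that $\widehat f_x(z)/z$ is non-decreasing for $z>0$. The map $f$ is \textit{regular} (on a given set) if there is $r>0$ such that $\widehat f_x(r)\leq1$ for every $x$ (in that set). The number $1/r$ is called a \textit{bound} for $f$. A \textit{regular diffeomorphism} is required to have a regular inverse.

By the Cauchy estimates, polynomials are regular on bounded sets. So is inversion on sets of operators with uniformly bounded inverses, and so are $x\mapsto|x|$ and $x\mapsto x/|x|$ away from the origin. The usual cut-off functions built from $\exp(-1/t)$ are regular, and all cut-off functions below are of this kind. Fix one, $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$.

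For $\eps\leq1$, a scale $s$ is \textit{$\eps$-slow} if $s\leq\eps$ and the function $\log s$ on $N_s$ satisfies $\widehat{\log s}_x(1)\leq\eps$ for every $x$. Such a scale is $\eps$-Lipschitz for $d$.

The following facts are standard. The proof is recalled because the uniformity of the bounds matters.

\begin{lem}\label{calculus}
The following hold, with bounds depending only on the bounds of the data.
\begin{enumerate}
\item $\widehat{h\circ f}_x\leq\widehat h_{f(x)}\circ\widehat f_x$. In particular, compositions of regular maps are regular.
\item If $f$ is a regular map between model spaces and $Df$ is everywhere invertible with $\|Df^{-1}\|\leq\Lambda$, then $f$ is a regular diffeomorphism.
\item If $s$ is $1$-slow and $f:N_s\times\Hil\to\Hil$ is regular on a set, then $Df$ is a bounded regular operator-valued map on that set.
\item The flow of a bounded regular vector field on $N\times\Hil$ or on $\Hil$ is regular for times in $[-1,1]$. The field may depend regularly on time and on parameters, and then the flow is jointly regular.
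\end{enumerate}
\end{lem}

\begin{proof}
Point 1 holds coefficient by coefficient. This follows from the Fa\`a di Bruno formula and the inequality $j!\,k_1!\cdots k_j!\leq(k_1+\dots+k_j)!$, valid for $k_i\geq1$.

In 2, completeness and the bound on $Df^{-1}$ allow one to lift paths. So $f$ is a covering, hence a diffeomorphism. Let $h$ be the inverse of $f_x$ and let $p$ be the nonlinear part of $f_x$. Then $h=Df_x(0)^{-1}(\id-p\circ h)$, and $\widehat p(y)\leq(y/r)^2$ for $y\leq r$. By induction on the order of truncation of the series, $\widehat h(z)\leq2\Lambda z$ whenever $2\Lambda z\leq r$ and $4\Lambda^2z\leq r^2$.

Point 3 follows from $((k+1)!)^2\leq4^k(k!)^2$. Indeed, in the chart centred at $x$, the frame that identifies the tangent spaces with $\n$ is a polynomial in $\xi$ and $s/s(x)$ with bounded coefficients.

For 4, treat time and the parameters as additional variables, and work on a bounded subset of one centred chart. There the field $X$ has a bound $1/r$ that does not depend on the centre. By 1, a truncation $y(t)$ of the series of the time $t$ map, evaluated at $z$, satisfies $y(t)\leq z+\int_0^t\widehat X(y)\leq z+r^{-1}\int_0^ty$ as long as $y\leq r$. Gronwall's inequality concludes the proof. Regularity in the final time follows by making it a parameter that multiplies the field.
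\end{proof}

Let $P$ be a model space, let $s$ be $\eps$-slow and let $u:N_s\times P\to\n$ be bounded and regular. Suppose that $s\equiv1$ or that $\eps|u|\leq1/2$. The group law shows that $(x,p)\mapsto x\cdot(s(x)u(x,p))$ is a regular map to $N_s$, with derivative
\begin{equation}\label{push}
dx+du+O(\eps|u|)\,(|dx|+|du|).
\end{equation}
Conversely, if $h:N\times P\to N$ is regular and $d(x,h(x,p))$ is bounded, then $x^{-1}h(x,p)$ is a bounded regular map to $\n$.

Given a model space $X$, a regular diffeomorphism $X\times S^i\to X\times S^j$ is called \textit{tame} if it moves the $X$-coordinate by a bounded amount. Here $S^i$ is a product of $i\geq0$ copies of $S$. The bounds of a tame diffeomorphism include this amount and a bound for the inverse.

\subsection{Kernels of positive type on the Heisenberg groups}

The wrinkles will be made from Gaussian kernels. The centre of $N$ is detected by giving them a complex exponent. For $\F=\C$ this exponent is, up to normalisation and a real quadratic term, the complex kernel of negative type in Lemma 2.1.3 of \cite{RS}. Since derivatives must be controlled, the classical Fock space realisation is written out.

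\begin{lem}\label{phase}
For every $1$-slow scale $s$ there is a regular map $\Phi_s:N_s\to\Hil$, with an absolute bound, such that $|\Phi_s|\leq C$ and $C^{-1}|\xi|\leq|D\Phi_s\,\xi|\leq C|\xi|$ for every tangent vector $\xi$.
\end{lem}

\begin{proof}
Consider first a constant scale $a\leq1$. Let $\ell$ be a coordinate function on $\mathrm{Im}\,\F$, or $\ell=0$ if $\F=\R$. Write $\ell\omega(v,w)=\mathrm{Re}\langle Jv,w\rangle$, where $J$ is a real skew-adjoint operator of norm at most $1$. On $V\otimes_\R\C$ the operator $1+iaJ$ is positive. Put $\iota=a^{-1}(1+iaJ)^{1/2}$ and
\[\Phi(v,z)=\exp\Big(\frac{i\ell(z)}{a}-\frac{|v|^2}{2a^2}\Big)\bigoplus_{k\geq0}\frac{(\iota v)^{\otimes k}}{\sqrt{k!}}.\]
If $y^{-1}x=(v,z)$, then $\langle\Phi(x),\Phi(y)\rangle=\exp(i\ell(z)/a-|v|^2/2a^2)$. Thus $|\Phi|=1$ and left translations of $N$ are implemented by linear isometries. It is therefore enough to estimate derivatives at the identity. There $\Phi$ is regular on $N_a$ with an absolute bound, and $|D\Phi(v,z)|^2=(|v|^2+\ell(z)^2)/a^2$. The direct sum $\Phi^a$ of these maps over all $\ell$ solves the problem for the scale $a$.

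In general take $\Phi_s=\bigoplus_{j\geq0}\chi(j+\log_2s)\,\Phi^{2^{-j}}$. Near each point at most five terms are non-zero, and for these $2^{-j}$ is comparable to $s$. For one of them the coefficient is locally equal to $1$, which gives the lower estimate.
\end{proof}

\section{Absorption of the Hilbert sphere}

The aim of this section is a tame diffeomorphism $N_s\times S\to N_s$ with bounds independent of the slow scale $s$. Subsection \ref{fixedscale} treats Hilbert space at a fixed scale. Subsection \ref{concord} provides the isotopy needed to pass from one scale to the next, and Subsection \ref{varscale} combines the two.

\subsection{Absorption at a fixed scale}\label{fixedscale}

The sphere $S$ is Lipschitz contractible \cite{BS}. A regular contraction is needed here, so one is constructed in the next proof. It is then used to trivialise the parallel transport map of \cite{TT}, for the Hilbert--Schmidt orthogonal group acting on $S$. Point 2 says that $S$ is a direct factor of $\Hil$.

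\begin{lem}\label{factor}
There are regular maps $U:[0,1]\times S\to\mathrm O(\Hil)$, $\pi:\Hil\to S$ and $T:\Hil\times S\to\Hil$ with the following properties.
\begin{enumerate}
\item $U_0(\theta)=U_t(e)=1$ and $U_1(\theta)e=\theta$.
\item $|T(x,\theta)-x|$ is bounded, and
\[\pi(T(x,\theta))=\theta,\qquad T(x,\pi(x))=x,\qquad T(T(x,\theta),\theta')=T(x,\theta').\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $e=e_0,e_1,\dots$ be an orthonormal basis. Let $j:\mathbf N^2\to\mathbf N$ be injective with $j(k,l)>\max(k,l)$. The polynomial $Q(\theta)=\sum\theta_k\theta_le_{j(k,l)}$ maps $S$ to $S\cap e^\perp$. Let $P_m$ be the projection on the span of $e_0,\dots,e_m$. Given $\theta\in S$, take the least $m$ with $|P_m\theta|^2\geq1/2$. Then $|P_mQ(\theta)|\leq|P_{m-1}\theta|^2<1/2$, so
\[|\theta+Q(\theta)|\geq\tfrac1{\sqrt2}-\tfrac12.\]
Hence the segments $[e,Q(\theta)]$ and $[Q(\theta),\theta]$ stay uniformly away from $0$. Normalising and reparametrising them gives a regular map $(t,\theta)\mapsto\gamma_t(\theta)\in S$ with $\gamma_0(\theta)=e$ and $\gamma_1(\theta)=\theta$. Let $\mathfrak g$ be the Hilbert space of skew-adjoint Hilbert--Schmidt operators. Define $\zeta_t(\theta)\in\mathfrak g$ by $\zeta_ty=\langle y,\gamma_t\rangle\dot\gamma_t-\langle y,\dot\gamma_t\rangle\gamma_t$, so that $\zeta_t\gamma_t=\dot\gamma_t$.

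Identify the domain of $\pi$ with $L^2([0,1],\mathfrak g)$. For $x$ in this space, let $E_x(\tau)$ be the orthogonal operators that solve $E_x'=E_xx$ with $E_x(0)=1$. The $k$-th derivative of $E_x(\tau)$ in the directions $y_1,\dots,y_k$ is a sum of integrals over the $k!$ simplices that fill $[0,\tau]^k$. The integrands are products of the $y_i$ and of orthogonal operators. So this derivative has norm at most $\prod\|y_i\|_{L^1}\leq\prod\|y_i\|_{L^2}$, and $x\mapsto E_x$ is regular for the supremum norm. For $k=1$,
\[D_xE_x(1)\,y=\Big(\int_0^1E_x(\tau)y(\tau)E_x(\tau)^{-1}d\tau\Big)E_x(1).\]

Let $\varphi^\theta_t$ be the flow of the bounded regular time-dependent field $x\mapsto E_x^{-1}\zeta_t(\theta)E_x$. By the last formula, $E_{\varphi^\theta_t(x)}(1)=U'_t(\theta)E_x(1)$, where $\partial_tU'_t=\zeta_tU'_t$ and $U_0'=1$. Taking $x=0$ shows that $U'$ is regular. Moreover $U'_t(\theta)e=\gamma_t(\theta)$. Define
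\[U_t(\theta)=U'_t(\theta)U'_t(e)^{-1},\qquad\pi(x)=E_x(1)e,\qquad T(x,\theta)=\varphi_1^\theta\circ\big(\varphi_1^{\pi(x)}\big)^{-1}(x).\]
The stated properties follow, because $\pi\circ\varphi^\theta_1=U_1'(\theta)\,\pi$ and $U_1'(\theta)e=\theta$.
\end{proof}

The lemma allows one to \textit{transplant} a map $G:P\times S\to P'\times S$ to the map
\[\widetilde G:P\times\Hil\to P'\times\Hil,\qquad\widetilde G(p,x)=(p',T(x,\theta')),\quad\text{where }(p',\theta')=G(p,\pi(x)).\]
By point 2, transplanting respects compositions and sends $G_0\times\id_S$ to $G_0\times\id_\Hil$. Hence it sends tame diffeomorphisms to tame diffeomorphisms.

The next proof uses Klee's pair of shears \cite{Klee} and a periodic form of Mazur's stable equivalence argument \cite{Mazur}.

\begin{lem}\label{absorb}
There is a tame diffeomorphism $\psi:\Hil\times S\to\Hil$.
\end{lem}

\begin{proof}
It is enough to find a tame diffeomorphism $\R\times S\times S\to\R\times S$ and to transplant it.

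Let $Z=S\times\Hil$, with coordinates $(\theta,w)$. Put $o=(e,0)$ and $Z_\rho=\{|w|\leq\rho\}$. Stereographic projection identifies $\{\theta\neq-e\}$ with the Hilbert space $L=e^\perp\times\Hil$, and $o$ with $0$. By Lemma \ref{factor} there is a cap around $e$ on which $|U_t(\theta)^{-1}\theta-e|\leq1$ for every $t$. Let $\chi_1:S\to[0,1]$ be a cut-off function that vanishes near $e$ and equals $1$ outside the cap. Let $\iota_1$ be the time one map of the field $(0,\chi(|w|)\chi_1(\theta)\theta)$, and let
\[\iota_2(\theta,w)=\big(U_{\chi(4|w|-4)}(w/|w|)^{-1}\theta,\;w\big).\]
The regular diffeomorphism $\iota=\iota_2\iota_1$ is the identity outside $Z_2$ and on a small ball $B_0\subset L$ about $o$. The first coordinate of $\iota(\theta,0)$ equals $e$ if $\theta$ is outside the cap, and is within distance $1$ of $e$ otherwise. So there are $\eta_0\in(0,1)$ and a ball $B\subset L$ about $o$ such that $\iota(Z_{\eta_0})\cup B_0\subset B$.

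Choose $\mu<1$ with $\mu B\subset B_0$. The flow of a cut-off radial field gives a regular diffeomorphism $\beta$ of $Z$ that is multiplication by $\mu$ on $B$ and is the identity outside $2B$. Choose $\rho\geq2$ with $2B\subset Z_\rho$, put $\eta=\eta_0/\rho$, and define
\[p(\theta,w)=(\theta,\eta w),\qquad p'=\beta\,\iota\,p,\qquad p''=\mathrm{diag}(\mu,\mu\eta)\in\mathrm{GL}(L).\]
Then
\[p'=p\ \text{ outside }Z_{\rho/\eta},\qquad p'(Z_{\rho/\eta})=Z_\rho,\qquad p'(Z_\rho)\subset B_0,\qquad p'=p''\ \text{ on }B_0.\]
Thus the iterates of $p'$ converge to $o$ uniformly on bounded sets. Also, the backward orbit of any other point leaves $Z_\rho$, in a time controlled by its distance to $o$. Consequently the limits
\[\lim_{n\to\infty}(p')^np^{-n}:S\times(\Hil\setminus\{0\})\to Z\setminus\{o\},\qquad\lim_{n\to\infty}(p'')^{-n}(p')^n:Z\to L\]
are locally stationary and are diffeomorphisms. Their composition $\Xi$ satisfies $\Xi p=p''\Xi$. On the set $\{\eta\leq|w|\leq1\}$ it is a fixed finite composition of regular maps with regular inverses. The image of this set is bounded and bounded away from $0$.

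Identify $\R\times S\times S$ with the domain of $\Xi$ by $(t,\theta,\theta')\mapsto(\theta,\eta^t\theta')$. Identify $\R\times S$ with $L\setminus\{0\}$ by $(t,\theta)\mapsto(p'')^t\theta$. Both identifications and their inverses are regular for bounded $t$, because the flow $(p'')^t$ is uniformly transverse to the unit sphere. In these coordinates $\Xi$ commutes with $t\mapsto t+1$, so it is tame.
\end{proof}

\subsection{Concordances and isotopies}\label{concord}

The following lemma is used twice: to change the scale of $\psi$, and in the final gluing. Its proof combines Klee's shears with the infinite repetition argument for operators of \cite{Kuiper}.

\begin{lem}\label{concordance}
Let $h$ be a tame diffeomorphism of $N$. There is a tame diffeomorphism $c$ of $N\times\R\times S$ that is the identity where the real coordinate is at most $0$, and equals $h\times\id$ where it is at least $1$. The bounds of $c$ depend only on those of $h$.
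\end{lem}

\begin{proof}
Let $u(x)=x^{-1}h(x)$. Consider on $N\times\n$ the two flows
\[P_t(x,w)=\big(x,\;w\cdot tu(x)\big),\qquad P'_t(x,w)=\big(x\cdot tu',\;(tu')^{-1}\cdot w\big),\quad u'=u(h^{-1}(xw)).\]
The second is a flow because it preserves $xw$. Their fields are bounded and regular for bounded $w$, and $P_1'P_1(x,0)=(h(x),0)$. Let $A(x)$ be the derivative in $w$, at $(x,0)$, of the second component of $P_1'P_1$. The full derivative is triangular there and has a bounded inverse. So $A$ and $A^{-1}$ are bounded and regular.

Let the flows act on $N\times\ell^2(\n)$ through the first summand of $\ell^2(\n)$. On $\ell^2(\n)$,
\[\mathrm{diag}(A^{-1},1,1,\dots)=\mathrm{diag}(A^{-1},A,A^{-1},A,\dots)\,\mathrm{diag}(1,A^{-1},A,A^{-1},\dots).\]
By Whitehead's lemma, $\mathrm{diag}(A^{-1},A)$ is a product of six elementary matrices with off-diagonal entries among $\pm1,\pm A^{\pm1}$. Hence the left-hand side is a product of twelve operators $1+B_i(x)$, where $B_i$ is bounded and regular and $B_i^2=0$. Each of them is the time one map of the field $(0,B_i(x)w)$.

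Apply these twelve maps, then $P_1$ and then $P'_1$, after multiplying all fourteen fields by $\chi(|w|/\rho)$. For large $\rho$ the cut-off has no effect on the composition near $\{w=0\}$. The result is a tame diffeomorphism $\tau$ of $N\times\ell^2(\n)$ that is the identity for $|w|\geq2\rho$. It satisfies $\tau(x,0)=(h(x),0)$, and the derivative in $w$ of its second component is the identity along $\{w=0\}$. Therefore
\[\tau^{-1}(h(x),w)=\big(x\cdot p_1(x,w),\;w+p_2(x,w)\big),\]
where $p_1$ and $p_2$ are regular and $p_1$, $p_2$ and $Dp_2$ vanish along $\{w=0\}$.

Let $\tau_1$ be the map obtained from the right-hand side by multiplying $p_1$ and $p_2$ by $\chi(|w|/\eps)$. By \eqref{push},
\[D\tau_1=\begin{pmatrix}1&O(1)\\0&1\end{pmatrix}+O(\eps).\]
So for small $\eps$ it is a tame diffeomorphism, by Lemma \ref{calculus}. The map $\tau\tau_1$ equals $h\times\id$ for $|w|\leq\eps$ and is the identity for $|w|\geq2\rho$. To obtain $c$, write it on $\{w\neq0\}$ in terms of $w/|w|$ and a suitable decreasing affine function of $\log|w|$.
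\end{proof}

\begin{lem}\label{isotopy}
Let $h$ be a tame diffeomorphism of $\Hil$. There is a uniformly tame family $(G_t)_{t\in[0,1]}$ of diffeomorphisms of $\Hil\times\Hil$, jointly regular in all variables, with $G_0=\id$ and $G_1=h\times\id$.
\end{lem}

\begin{proof}
Take $c$ from Lemma \ref{concordance} with $\F=\R$, and write $h$ also for $h\times\id$. Let $c_a$ be the conjugate of $c$ by the translation by $a$ of the real coordinate. If $a\leq b$, then $c_ac_b^{-1}$ and $c_b^{-1}c_a$ are supported over $[a,b+1]$. So each of the products
\[G'_t=\prod_{n\in\mathbf Z}c_{4n}\,c_{4n+2t}^{-1},\qquad G''_t=\prod_{n\in\mathbf Z}c_{4n+2+2t}^{-1}\,c_{4n+2}\]
has factors with disjoint supports. Both are the identity for $t=0$. For $t=1$ they are given over one period by
\[\begin{array}{c|cccc}
&[0,1]&[1,2]&[2,3]&[3,4]\\\hline
G_1'&c_0&h&hc_2^{-1}&\id\\
G_1''&c_0^{-1}h&\id&c_2&h
\end{array}\]
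Thus $G_1'G_1''=h$. Transplant $G_t'G_t''$ from $\Hil\times\R\times S$ to $\Hil\times(\R\times\Hil)$.
\end{proof}

\subsection{Absorption at a variable scale}\label{varscale}

\begin{prop}\label{variable}
There is $\eps_0>0$ with the following properties.
\begin{enumerate}
\item For every $\eps_0$-slow scale $s$ there is a tame diffeomorphism $\Psi_s:N_s\times S\to N_s$ with absolute bounds.
\item The map $M\times S\to M$ given by $(x,a,\theta)\mapsto(\Psi_{\eps_0a}(x,\theta),a)$ is a bi-Lipschitz homeomorphism, both for $g_\F$ and for $g_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $\psi$ from Lemma \ref{absorb} and put $\psi'(x,\theta)=2\psi(x/2,\theta)$. Identify the real Hilbert space $V$ with $\Hil\times\Hil$. Lemma \ref{isotopy}, applied to $\psi'\psi^{-1}$, gives a regular family $\psi_a:V\times S\to V$, for $a\in[1,2]$, of uniformly tame diffeomorphisms from $\psi\times\id$ to $\psi'\times\id$. Reparametrise it to be constant near the endpoints. Extend it to all $a>0$ by $\psi_{2a}(2v,\theta)=2\psi_a(v,\theta)$. By homogeneity, $u(a,v,\theta)=\psi_a(v,\theta)-v$ satisfies
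\begin{equation}\label{ubound}
|u|\leq Ca,\qquad|du|\leq C(|da|+|dv|+a|d\theta|).
\end{equation}
Moreover $\psi_a$ is $C$-bi-Lipschitz for the metric $|dv|^2+a^2|d\theta|^2$ on its domain.

For $x=(v,z)$ define $\Psi_s(x,\theta)=x\cdot(u(s(x),v,\theta),0)$. By homogeneity, $u(s(x),v,\theta)/s(x)$ is bounded and regular on $N_s\times S$. Hence $\Psi_s$ is regular with bounded displacement, and the bounds are absolute. Its $V$-coordinate is $\psi_{s(x)}(v,\theta)$, and
\begin{equation}\label{alpha}
\Psi_s^*\alpha=\alpha+2\omega(dv,u)-\omega(u,du).
\end{equation}
Recall that $s\leq\eps_0$ and that $s$ is $\eps_0$-Lipschitz. So $s\circ\Psi_s=(1+O(\eps_0))s$, and $D\Psi_s$ differs by $O(\eps_0)$ from the direct sum of $D\psi_{s(x)}$ and the identity of $\mathrm{Im}\,\F$. For small $\eps_0$, point 1 follows from Lemma \ref{calculus}.

In 2 the map is bijective by 1. On the variables $(a,v,\theta)$ it is bi-Lipschitz from the metric $(da^2+|dv|^2)/a^2+|d\theta|^2$ to the metric $(da^2+|dv|^2)/a^2$. By \eqref{ubound} and \eqref{alpha}, it changes $\alpha$ by at most
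\[Ca^2\big(|da|/a+|dv|/a+|d\theta|\big).\]
As $a\leq1$, for either metric the derivative is triangular, bounded and has a bounded inverse.
\end{proof}

\section{Reduction of the dilatation and bi-Lipschitz equivalence}

Subsection \ref{wrinkles} constructs a wrinkle over one hemisphere. In Subsection \ref{reducing} two opposite wrinkles are used to reduce the dilatation of any sufficiently smooth diffeomorphism of $N$. This is applied in Subsection \ref{proofmain} to compensate for the anisotropy of the maps $\delta_a$, which proves the theorem. The last subsection draws the consequences.

\subsection{Wrinkling over a hemisphere}\label{wrinkles}

From now on $S$ is identified with $\Hil\cup\{\infty\}$ by stereographic projection. The coordinate is called $t$, and the metric is $2|dt|/(1+|t|^2)$. It is essential that the constants $C$ in the next lemma do not depend on $\sigma$.

\begin{lem}\label{wrinkle}
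Let $s$ be $\eps_0$-slow and let $\sigma\geq1$. Let $\phi:N_s\to\Hil$ be regular, with $|\phi|\leq C$ and $\|D\phi\|\leq C\sigma$. There are $\eta\in(0,1)$ and a tame diffeomorphism $W$ of $N_s\times S$ with the following property. If $(\xi,\zeta)$ is a tangent vector at $(x,t)$, $A=D\phi(x)$ and $\nu=|DW(\xi,\zeta)|$, then
\begin{enumerate}
\item $\nu\leq C\big(|\xi|+|A\xi|+|\zeta|/\eta\big)$,
\item $|\xi|+|A\xi|+\eta|\zeta|\leq C\sigma\nu$,
\item $|A\xi|\leq C\nu$ if $|t|\leq2$.
\end{enumerate}
The number $\eta$ and the bounds of $W$ depend only on $\sigma$ and on the bound of $\phi$.
\end{lem}

\begin{proof}
The operator $B=(1+A^*A)^{-1}A^*$ depends regularly on $x$, by Lemma \ref{calculus}. Since $1-BA=(1+A^*A)^{-1}$, the spectral theorem gives
\begin{equation}\label{norms}
\|B\|,\ \|AB\|,\ \|A(1-BA)\|\leq1.
\end{equation}
Put $b(t)=\chi(|t|/2\eta)\,t$ and $W=W_3W_2W_1$, where
\[W_1(x,t)=(x,\eta t),\quad W_2(x,t)=\big(x\cdot(-s(x)B(x)b(t)),\,t\big),\quad W_3(x,t)=(x,t+\phi(x)).\]
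The maps $W_1$ and $W_3$ act on $S$ by M\"obius transformations with bounded parameters, so they are tame. One has $|b|\leq4\eta$ and $\|Db\|\leq C$. By \eqref{push} and Lemma \ref{calculus}, $W_2$ is tame for small $\eta$.

The map $DW_1$ sends $(\xi,\zeta)$ to $(\xi,\zeta_1)$, where $\eta|\zeta|\leq|\zeta_1|\leq|\zeta|/\eta$. Consider the linear map $(\xi,\zeta_1)\mapsto(\xi',\zeta')$ given in the stereographic coordinate by
\begin{equation}\label{linear}
\xi'=\xi-B\,Db\,\zeta_1,\qquad\zeta'=\zeta_1+A\xi'.
\end{equation}
It equals $D(W_3W_2)$ outside the support of $b$. On that support it differs from $D(W_3W_2)$ by $O(\eta)$, with a constant that depends only on $\sigma$ and on the bound of $\phi$. As $\phi$ is bounded, the spherical norms at $\eta t$ and at $\eta t+\phi$ are comparable. So
\[|\zeta'|\leq C(|\zeta_1|+|A\xi'|),\qquad|\zeta_1|\leq C(|\zeta'|+|A\xi'|).\]
By \eqref{norms}, also $|\xi-\xi'|+|A\xi-A\xi'|\leq C|\zeta_1|$. With $\nu'=|\xi'|+|\zeta'|$, these inequalities give
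\[\nu'\leq C(|\xi|+|A\xi|+|\zeta_1|),\qquad|\xi|+|A\xi|+|\zeta_1|\leq C\sigma\nu'.\]
The second one shows that for small $\eta$ the error term is at most $\nu'/4$. Then $\nu$ and $\nu'$ are comparable up to an absolute constant, and 1 and 2 follow.

If $|t|\leq2$, then $Db=1$ at $\eta t$. Eliminating $\zeta_1$ from \eqref{linear} gives $\xi=(1-BA)\xi'+B\zeta'$. Here $\zeta'$ is based at a point of bounded norm, where the Euclidean and spherical norms are comparable. So 3 follows from \eqref{norms}.
\end{proof}

\subsection{Reducing the dilatation}\label{reducing}

Let $f$ be a smooth diffeomorphism of $N$ and let $\lambda:N\to(0,\infty)$ be smooth. The pair $(f,\lambda)$ is \textit{of type $(K,r)$} if for every point $x$ and every tangent vector $\xi$ at $x$,
\begin{equation}\label{type}
K^{-1}\lambda(x)|\xi|\leq|Df\,\xi|\leq K\lambda(x)|\xi|,\qquad\widehat f_x(r)\leq2Kr\lambda(x),\qquad\widehat{\log\lambda}_x(r)\leq1.
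\end{equation}
Thus $\lambda$ is an approximate conformal factor, and the linear dilatation of $f$ is at most $K^2$. Notice that $\log\lambda$ is $1/r$-Lipschitz.

\begin{prop}\label{reduce}
There are constants $q\geq2$ and $K_0\geq1$, and numbers $\eps(K)\in(0,1)$ for $K\geq K_0$, with the following property. If $(f,\lambda)$ is of type $(K,r)$ with $K\geq K_0$, $r\leq1$ and $\lambda\leq1$, then there is a pair $(f',\lambda')$ of type $(K/q,\eps(K)r)$ such that for every $x$,
\[d(f^{-1}f'(x),x)\leq r,\qquad q^{-2}\leq\lambda'(x)/\lambda(x)\leq q^2.\]
\end{prop}

\begin{proof}
Let $\sigma\geq1$ be a constant, to be fixed in Step 3.

\textit{Step 1: the scales.} For $\eps\leq1$ put $s_X=\eps r$ and $s_Y=\eps r\,\lambda\circ f^{-1}$. Denote $X=N_{s_X}$ and $Y=N_{s_Y}$. Then $f:X\to Y$ is $K$-bi-Lipschitz. For $\eps=1$, \eqref{type} and Lemma \ref{calculus} show that $f$, $f^{-1}$ and $\log s_Y$ are regular, with bounds depending only on $K$. Passing to a smaller $\eps$ multiplies the $k$-th coefficients of $\widehat f$ and $\widehat{f^{-1}}$ by $\eps^{k-1}$, and that of $\widehat{\log s_Y}$ by $\eps^k$.

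Put $s_X'=Ks_X/\sigma$ and $s_Y'=Ks_Y/\sigma$. For all $\eps$ small enough in terms of $K$ and $\sigma$, the four scales are $\eps_0$-slow, and the series of the maps
\[f:X\to N_{s_Y'},\qquad f^{-1}:Y\to N_{s_X'}\]
are at most $2\sigma$ at $z=1$. Take the maps of Lemma \ref{phase} and put
\[\phi_X=\Phi_{s'_Y}\circ f:X\to\Hil,\qquad\phi_Y=\Phi_{s_X'}\circ f^{-1}:Y\to\Hil.\]
They satisfy the hypotheses of Lemma \ref{wrinkle} with bounds that depend \textit{only on $\sigma$}. That lemma gives diffeomorphisms $W_X$ of $X\times S$ and $W_Y$ of $Y\times S$, with a common $\eta=\eta(\sigma)$. Take $K_0\geq\sigma^2/\eta^2$.

Let $j(t)=t/|t|^2$, which is an isometry of $S$ exchanging the hemispheres. With the maps of Proposition \ref{variable}, define
\[f'=\Psi_{s_Y}\circ W_Y\circ(f\times j)\circ W_X^{-1}\circ\Psi_{s_X}^{-1}:X\to Y.\]

\textit{Step 2: the derivative.} Let $(\xi,\zeta)\neq0$ be tangent to $X\times S$ at $(x,t)$. Let $\nu_X$ and $\nu_Y$ be the norms of its images under $\Psi_{s_X}W_X$ and $\Psi_{s_Y}W_Y(f\times j)$ respectively. The quotients $\nu_Y/\nu_X$ are exactly the stretches of $f':X\to Y$. The maps $\Psi$ change norms by absolute factors only. By Lemma \ref{phase}, up to absolute factors,
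\[|D\phi_X\,\xi|\asymp\frac\sigma K|Df\,\xi|,\qquad|D\phi_Y\,Df\,\xi|\asymp\frac\sigma K|\xi|.\]
Hence points 2 and 3 of Lemma \ref{wrinkle}, applied to $W_X$, give
\[|\xi|\leq C\sigma\nu_X,\qquad|\zeta|\leq\frac{C\sigma}\eta\nu_X,\qquad|Df\,\xi|\leq\begin{cases}CK\nu_X&\text{always},\\CK\nu_X/\sigma&\text{if }|t|\leq2.\end{cases}\]
Point 1, applied to $W_Y$, gives
\[\nu_Y\leq C\Big(|Df\,\xi|+\frac\sigma K|\xi|+\frac{|\zeta|}\eta\Big)\leq C|Df\,\xi|+C\Big(\frac{\sigma^2}K+\frac\sigma{\eta^2}\Big)\nu_X.\]
Since $K\geq\sigma^2/\eta^2$, the last parenthesis is at most $2K/\sigma$. The same estimates hold with $X$ and $Y$ exchanged and $t$ replaced by $j(t)$. So there is an absolute constant $C_1\geq1$, independent of $\sigma$, such that
\begin{equation}\label{ratio}
\frac1{C_1K}\leq\frac{\nu_Y}{\nu_X}\leq C_1K,\qquad\frac{\nu_Y}{\nu_X}\leq\frac{C_1K}\sigma\ \text{ if }|t|\leq2,\qquad\frac{\nu_Y}{\nu_X}\geq\frac\sigma{C_1K}\ \text{ if }|t|\geq\tfrac12.
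\end{equation}

\textit{Step 3: the new conformal factor.} Fix $q=2C_1$ and $\sigma=4C_1^4$, so that $C_1/\sqrt\sigma=1/q$ and $2\sqrt\sigma=q^2$. Let $\beta:S\to[-\frac12,\frac12]$ be a regular function equal to $-\frac12$ for $|t|\leq\frac12$ and to $\frac12$ for $|t|\geq2$. In each of the regions $|t|\leq\frac12$, $\frac12\leq|t|\leq2$ and $|t|\geq2$, the inequalities \eqref{ratio} give
\[\frac qK\leq\sigma^{-\beta(t)}\frac{\nu_Y}{\nu_X}\leq\frac Kq.\]
Let $t(x)$ be the $S$-coordinate of $(\Psi_{s_X}W_X)^{-1}(x)$ and define
\[\lambda'(x)=\sigma^{\beta(t(x))}\,\frac{s_Y(f'(x))}{s_X}=\sigma^{\beta(t(x))}\,\lambda(f^{-1}f'(x)).\]
Then $(f',\lambda')$ satisfies the first condition of \eqref{type} with the constant $K/q$.

The maps $W$ and $\Psi$ are tame and $f$ is $K$-bi-Lipschitz. So $f^{-1}f'$ moves the points of $X$ by an amount bounded in terms of $K$, independently of $\eps$. Fix $\eps$, depending only on $K$, so small that $d(f^{-1}f'(x),x)\leq r/2$. Then $\lambda(f^{-1}f'(x))/\lambda(x)\in[\frac12,2]$, which gives the stated estimate for $\lambda'/\lambda$.

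Finally, $f':X\to Y$ and $\log\lambda':X\to\R$ are regular with bounds depending only on $K$. So there is $z\in(0,1)$, depending only on $K$, such that in the charts of $X$ and $Y$,
\[\widehat{f'}_x(z)\leq2(K/q)\,\sigma^{\beta(t(x))}z,\qquad\widehat{\log\lambda'}_x(z)\leq1.\]
These are the other two conditions of \eqref{type}, for the radius $z\eps r$. Put $\eps(K)=z\eps$.
\end{proof}

\subsection{Proof of the theorem}\label{proofmain}

Proposition \ref{reduce} is now applied in two ways. First it replaces a strongly contracting automorphism $\delta_{1/\kappa}$ by a strong contraction $F$ of bounded dilatation. Then it keeps the dilatation bounded while $F$ is iterated. The radius $r$ that is lost in each application is recovered because $F$ contracts.

\begin{prop}\label{tower}
There are $\kappa>1$, diffeomorphisms $f_k$ of $N$ and scales $s_k$, for $k\geq0$, with $f_0=\id$ and $s_0=1$, such that the following hold uniformly in $k$.
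\begin{enumerate}
\item $f_k:N\to N_{s_k}$ is a regular diffeomorphism and $\log s_k$ is Lipschitz on $N_{s_k}$.
\item The ratio $s_{k+1}/s_k$ is at most $1/2$ and is bounded away from $0$.
\item $h_k=f_k^{-1}f_{k+1}\delta_\kappa$ is a tame diffeomorphism of $N$.
\end{enumerate}
\end{prop}

\begin{proof}
Increase $K_0$ so that $K_0=q^m$ for an integer $m$. Put $\eps_*=\prod_{i=m+1}^{2m+1}\eps(q^i)$, and choose an integer $n$ with
\[4K_0q^{-n}\leq\eps_*,\qquad(3q^2)^{m+1}q^{-n}\leq\tfrac12.\]
Let $\kappa=q^{2(m+n)}$. In centred charts $\delta_{1/\kappa}$ is linear, with stretches between $\kappa^{-2}$ and $\kappa^{-1}$. So the pair $(\delta_{1/\kappa},q^{-3(m+n)})$ is of type $(q^{m+n},1)$. Apply Proposition \ref{reduce} $n$ times; the conformal factor stays below $1$ throughout. One obtains a pair $(F,\mu)$ of type $(K_0,r_1)$, for some $r_1\leq1$, such that
\[0<\inf\mu\leq\sup\mu\leq q^{-n},\qquad\sup_xd(F(x),\delta_{1/\kappa}(x))<\infty.\]

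Put $r=\eps_*r_1/2$. Pairs $(f_k,\lambda_k)$ of type $(K_0,r)$ with $\lambda_k\leq1$ are constructed by induction, starting from $(\id,1)$. Observe that
\[\widehat F_x(r_1/2)\leq K_0r_1\mu(x)\leq r/2.\]
Given $(f_k,\lambda_k)$, put $\lambda=(\lambda_k\circ F)\,\mu$. Point 1 of Lemma \ref{calculus} gives
\[\widehat{f_kF}_x(r_1/2)\leq2K_0^2r_1\lambda(x),\qquad\widehat{\log\lambda}_x(r_1/2)\leq\tfrac12+\tfrac12.\]
So $(f_kF,\lambda)$ is of type $(qK_0^2,r_1/2)$. Apply Proposition \ref{reduce} $m+1$ times. The conformal factor stays below $q^{2(m+1)-n}\leq1$, and the result is a pair $(f_{k+1},\lambda_{k+1})$ of type $(K_0,r)$. This completes the induction.

Put $s_k=\lambda_k\circ f_k^{-1}$. Point 1 follows from \eqref{type} and Lemma \ref{calculus}.

By construction, $F_k=f_k^{-1}f_{k+1}$ is $F$ precomposed with a map of displacement at most $(m+1)r_1/2$. Since $F$ is $K_0q^{-n}$-Lipschitz, $d(F_k(x),F(x))\leq(m+1)r$. Hence $\lambda_k(F_k(x))$ and $\lambda_k(F(x))$ agree up to a factor $3^{m+1}$. At $y=f_{k+1}(x)$ the ratio
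\[\frac{s_{k+1}(y)}{s_k(y)}=\frac{\lambda_{k+1}(x)}{\lambda_k(F_k(x))}\]
therefore equals $\mu(x)$ up to a factor $(3q^2)^{m+1}$. This proves 2.

The identity $N_{s_{k+1}}\to N_{s_k}$ is a homothety in centred charts. So by 1 and 2, the maps $F_k$ are uniformly regular diffeomorphisms of $N$. They are at uniformly bounded distance from $F$, hence from $\delta_{1/\kappa}$. This proves 3.
\end{proof}

\begin{teo}\label{main}
For $\F=\C$ and for $\F=\Qu$, the space $\Hy^\infty_\F$ is bi-Lipschitz homeomorphic to $\Hy^\infty_\R$.
\end{teo}

\begin{proof}
Take $\kappa$, $f_k$, $s_k$ and $h_k$ from Proposition \ref{tower}. For $k\geq0$ define $I_k,J_k:N\times[0,1]\to M$ by
\[I_k(x,\tau)=\big(\delta_\kappa^{-k}(x),\,\kappa^{-k-\tau}\big),\qquad J_k(x,\tau)=\big(y,\,s_k(y)^{1-\tau}s_{k+1}(y)^\tau\big),\quad y=f_k(x).\]
The $I_k$ parametrise the slabs $\{\kappa^{-k-1}\leq a\leq\kappa^{-k}\}$ and are uniformly bi-Lipschitz for $g_\F$. The $J_k$ parametrise the slabs $\{s_{k+1}(y)\leq a\leq s_k(y)\}$, which fill $M$ because $s_k\leq2^{-k}$. They are uniformly bi-Lipschitz for $g_0$. Indeed, in the coordinates $(y,\log a)$ their derivatives are triangular. By points 1 and 2 of Proposition \ref{tower}, the entries and the inverses of the diagonal blocks are uniformly bounded.

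Consecutive slabs are glued according to
\[I_k(x,1)=I_{k+1}(\delta_\kappa(x),0),\qquad J_k(h_k(x),1)=J_{k+1}(\delta_\kappa(x),0).\]
Lemma \ref{concordance} gives uniformly bi-Lipschitz homeomorphisms $c_k$ of $N\times[0,1]\times S$ that equal the identity at $\tau=0$ and $h_k\times\id$ at $\tau=1$. By the gluing relations, the maps
\[(J_k\times\id_S)\circ c_k\circ(I_k\times\id_S)^{-1}\]
agree on common faces. They define a homeomorphism $(M,g_\F)\times S\to(M,g_0)\times S$ that is the identity on $\{a=1\}$. It is uniformly bi-Lipschitz on the slabs, so it is bi-Lipschitz for the length metrics.

Remove the factor $S$ on both sides with point 2 of Proposition \ref{variable}. This gives a bi-Lipschitz homeomorphism $(M,g_\F)\to(M,g_0)$ preserving $N\times\{1\}$, and Lemma \ref{blowup} concludes the proof.
\end{proof}

\subsection{Consequences}

A quasi-isometry between geodesic Gromov hyperbolic spaces, proper or not, induces a quasi-M\"obius homeomorphism of their boundaries (see Chapter 5 of \cite{BuS}). Maps at bounded distance induce the same homeomorphism.

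The \textit{Kor\'anyi metric} on $N$ is the left-invariant metric with gauge $(|v|^4+4|z|^2)^{1/4}$. Up to a constant factor, it is the inversion at the point $\infty$ of a visual metric on $\partial\Hy^\infty_\F=N\cup\{\infty\}$. This identity involves only finitely many points at a time, so it reduces to the classical one in finite dimension. For $\F=\C$ see also Proposition 1.3.2 in \cite{RS}.

\begin{cor}\label{heis}
The separable infinite-dimensional complex and quaternionic Heisenberg groups, with their Kor\'anyi metrics, are quasisymmetrically homeomorphic to $\Hil$.
\end{cor}

\begin{proof}
Compose the map of Theorem \ref{main} with an isometry so that its boundary map sends $\infty$ to $\infty$. Then apply the quasi-M\"obius condition to quadruples that contain $\infty$.
\end{proof}

\begin{cor}\label{pansu}
There is a bi-Lipschitz homeomorphism of $\Hy^\infty_\Qu$ that is not at bounded distance from any isometry.
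\end{cor}

\begin{proof}
Let $\varphi\neq\id$ be a bi-Lipschitz homeomorphism of $\Hil$ with bounded support. Then $(x,a)\mapsto(\varphi(x),a)$ is a bi-Lipschitz homeomorphism of $\Hy^\infty_\R$. Conjugate it to $\Hy^\infty_\Qu$. The resulting boundary map is not the identity, but it fixes a non-empty open set pointwise.

No isometry has such a boundary map. Indeed, it would fix the projection $o$ of one point of this set on the geodesic joining two others. It would then fix every ray from $o$ to the set, and so an open subset of $\Hy^\infty_\Qu$. Since geodesics extend uniquely, it would be the identity.
\end{proof}

\begin{cor}\label{tukia}
There is a transitive group of uniformly bi-Lipschitz homeomorphisms of $\Hy^\infty_\R$ whose action is not quasi-conjugate to any isometric action on $\Hy^\infty_\R$.
\end{cor}

\begin{proof}
Conjugate the isometry group of $\Hy^\infty_\Qu$ by the map of Theorem \ref{main}. This group contains a lattice of $\mathrm{Sp}(1,2)$, which has unbounded orbits and Kazhdan's property (T) (see \cite{BHV}). The distance of $\Hy^\infty_\R$ is a kernel of negative type \cite{FH}, and functions of negative type on a Kazhdan group are bounded. So every isometric action of the lattice on $\Hy^\infty_\R$ has bounded orbits. As boundedness of orbits is preserved by quasi-conjugacy, the claim follows.
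\end{proof}

\end{document}
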